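\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\CK}{\mathcal K}
\newcommand{\CB}{\mathcal B}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sv}{\mathsf v}

\begin{document}

\title[Local limit theorems over non-archimedean fields]{Local limit theorems for random walks on algebraic groups over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of rational points of a connected linear algebraic group over a non-archimedean local field. Let $\phi_n$ be the $n$-step density of an irreducible aperiodic random walk on $G$ whose steps have a continuous, compactly supported density. We determine how $\phi_n$ decays. The walk need not be symmetric, or invariant under any compact subgroup.

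For reductive $G$, in any characteristic, we prove that $\phi_n(g)\sim\psi(g)\rho^n n^{-\alpha}$, where $\alpha$ is half the split rank plus the number of positive indivisible roots. This is the non-archimedean counterpart of Bougerol's theorem.

For arbitrary $G$ in characteristic zero, we prove a dichotomy of Varopoulos type. If a central cocharacter of a Levi subgroup contracts the unipotent radical, then an asymptotic formula of the same shape holds, with an exponent given by Brownian motion in a cone. Otherwise $-\log(\rho^{-n}\phi_n)$ has order $n^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local limit theorems on reductive groups}

Let $F$ be a non-archimedean local field, $\mathbf G$ a connected linear algebraic group over $F$, and $G=\mathbf G(F)$. We assume throughout that $G$ is not compact. Let $\mu=\phi\,dg$ be a probability measure on $G$, where $dg$ is a left Haar measure, and let $\phi_n$ be the density of the convolution power $\mu^n$.

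We call $\mu$ \emph{admissible} if $\phi$ is continuous with compact support and, for each $g\in G$, we have $\phi_n(g)>0$ for all large $n$. The last condition expresses irreducibility and aperiodicity. It holds, for instance, if $\phi(e)>0$ and $\{\phi>0\}$ generates $G$ as a semigroup. A local limit theorem is an asymptotic formula for $\phi_n(g)$ as $n\to\infty$.

For real semisimple groups with finite center, such a formula was found by Bougerol \cite{Bou} in 1981. Over non-archimedean fields, the theory has been developed for isotropic walks on Bruhat--Tits buildings. Sawyer \cite{Saw} treated trees. Lindlbauer and Voit \cite{LV}, Tolli \cite{Tol}, and Cartwright and Woess \cite{CW} treated type $A$. Parkinson \cite{P1} and Trojan \cite{Tro} treated special vertices in all types, and Parkinson and Schapira \cite{PS} treated the chambers in type $\tilde A_2$. The survey \cite{P2} gives an account of the subject.

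In terms of the group, these results require $\phi$ to be bi-invariant under a maximal compact subgroup or an Iwahori subgroup. On free groups and homogeneous trees, Lalley \cite{Lal} was able to dispense with isotropy. In higher rank, the problem of removing the invariance hypothesis has, to our knowledge, remained open. Our first main result solves it.

\begin{theorem}\label{thm:red}
Let $\mathbf G$ be reductive, with $F$ of any characteristic. Let $d$ be the dimension of a maximal split torus and $\Phi^+_{\rm nd}$ the set of positive indivisible relative roots. For every admissible $\mu$, there are $\rho\in(0,1]$ and a continuous function $\psi>0$ on $G$ such that
\[
\lim_{n\to\infty}\rho^{-n}\,n^{d/2+|\Phi^+_{\rm nd}|}\,\phi_n(g)=\psi(g),
\]
uniformly on compact subsets of $G$.
\end{theorem}

In particular, the theorem applies to every $G$-invariant, irreducible and aperiodic walk of finite range on $G/K$, for any compact open subgroup $K$.

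\subsection{Groups with a unipotent radical}

Varopoulos \cite{Var} divided the connected real Lie groups into two classes, by a condition on their roots. For symmetric walks, the correction to the exponential decay of $\phi_n(e)$ is polynomial in one class and of the form $\exp(-cn^{1/3})$ in the other, in the sense of upper and lower bounds. For $p$-adic groups, bounds of this kind were obtained for symmetric walks on various classes of amenable groups by Mustapha \cite{M1,M2,M3} and Tessera \cite{Tes}.

Our second main result gives the classification for all connected $p$-adic linear algebraic groups, without symmetry, and with an exact asymptotic formula in the polynomial case. Suppose that $F$ has characteristic zero. Write $\mathbf G=\mathbf H\ltimes\mathbf R$, where $\mathbf H$ is reductive and $\mathbf R$ is the unipotent radical. We call $\mathbf G$ \emph{contracting} if the center of $\mathbf H$ has a cocharacter over $F$ whose weights on $\operatorname{Lie}\mathbf R$ are all positive. Reductive groups are contracting.

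\begin{theorem}\label{thm:gen}
Suppose that $F$ has characteristic zero, and let $\mu$ be admissible. There is $\rho\in(0,1]$ for which the following holds, uniformly for $g$ in compact subsets of $G$.
\begin{enumerate}
\item If $\mathbf G$ is contracting, then there is a continuous function $\psi>0$ such that
\[
\lim_{n\to\infty}\rho^{-n}\,n^{d/2+\beta}\,\phi_n(g)=\psi(g).
\]
Here $d$ is the dimension of a maximal split torus, and $\beta$ is the exponent (\S\ref{sec:DW}) of the cone $\CC$ of \S\ref{sec:cone} for the Euclidean structure of \S\ref{sec:tilt}.
\item If $\mathbf G$ is not contracting, then there are $c,C>0$ such that, for large $n$,
\[
e^{-Cn^{1/3}}\le\rho^{-n}\phi_n(g)\le e^{-cn^{1/3}}.
\]
\end{enumerate}
\end{theorem}

A unimodular group is contracting only if it is reductive. For example, $SL_2(F)\ltimes F^2$ falls under (2). The group $GL_2(F)\ltimes F^2$ falls under (1), and we show in \S\ref{sec:ex} that its exponent varies continuously with $\mu$. We do not determine the best constants in (2), and we do not treat non-reductive groups in positive characteristic.

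\subsection{Obstacles and strategy}

The proofs for isotropic walks rest on explicit Plancherel formulas for Hecke algebras, and the known bounds for amenable groups rest on symmetry. We use neither. We follow the walk along a cocompact solvable subgroup $U\rtimes\Lambda$, where $U$ is unipotent and $\Lambda\cong\mathbb Z^d$. This reduction, and the idea that returns are governed by a cone in $\Lambda\otimes\mathbb R$, go back to Varopoulos \cite{Var}.

There are two obstacles to an exact formula. The $\Lambda$-component of the walk does not have independent increments. Moreover, leaving the cone only makes a return less likely and does not rule it out. We deal with them as follows.

\begin{enumerate}
\item We mark some of the steps at random, by Nummelin's splitting \cite{Num}. The marked steps cut the $\Lambda$-component into independent blocks. At the same steps, the $U$-component receives an independent Haar distributed factor. This factor makes a return exponentially unlikely if the walk is then far outside the cone. See \S\ref{sec:walk}.

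\item We kill the walk at marked steps only, so that the theorem of Denisov and Wachtel \cite{DW1,DW2} applies to the blocks. We deduce a local limit theorem for the killed walk, and show that a long surviving bridge is far from the walls except near its two ends. See \S\ref{sec:kill}.

\item Far from the walls, the contributions to the $U$-component are contracted into a small open subgroup. Thus only the two ends of the path matter, and this gives the limit. A splitting of this kind was used by Le Page and Peign\'e \cite{LP} for real affine groups. See \S\ref{sec:contr}.
\end{enumerate}

In the non-contracting case the cone is empty. We treat this case in \S\ref{sec:B}.

\section{Preliminaries}

\subsection{Notation}

From now on, either $F$ has characteristic zero or $\mathbf G$ is reductive, and $\mu$ is admissible. Then $G$ is compactly generated. The letters $c,C$ denote positive constants which may change from line to line.

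If $\phi_n(g)>0$ and $\phi_k(g')>0$, then $\phi_{n+k}(gg')>0$. Taking $g'=e$ and using continuity, we see that on any compact set, $\phi_n>0$ for all large $n$.

Write $\mathbf G=\mathbf H\ltimes\mathbf R$ as above, with $\mathbf R=1$ in the reductive case. Let $\mathbf A$ be a maximal split torus of $\mathbf H$, of dimension $d$. Let $\mathbf M$ be its centralizer in $\mathbf H$, $\mathbf M\mathbf N$ a minimal parabolic subgroup of $\mathbf H$, and $W_0$ the relative Weyl group. Put $\mathbf U=\mathbf N\mathbf R$ and $U=\mathbf U(F)$. Let $\fu$ and $\fr$ be the Lie algebras of $\mathbf U$ and $\mathbf R$.

Fix a uniformizer $\varpi$ and put
\[
\Lambda=\{\chi(\varpi)\mid\chi\in X_*(\mathbf A)\},\qquad V=\Lambda\otimes\mathbb R,\qquad P=U\rtimes\Lambda .
\]
We write $\Lambda$ additively when it is viewed in $V$. The groups $\mathbf M(F)/\Lambda$ and the space $\mathbf H(F)/\mathbf{MN}(F)$ are compact \cite[\S9]{BT}. Hence $P$ is closed and cocompact in $G$, and so it is compactly generated. Every compact subset of $U$ lies in a compact open subgroup. In particular, $U$ and its quotients are unimodular, and $d\ge1$.

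\subsection{The cone}\label{sec:cone}

We identify a character $\chi$ of $\mathbf A$ with the linear form $a\mapsto-\log|\chi(a)|$ on $V$. Let $\Psi$ be the set of simple relative roots if $\mathbf G$ is reductive, and the set of weights of $\mathbf A$ on $\fu/[\fu,\fu]$ otherwise. Every weight of $\fu$ is a non-empty sum of elements of $\Psi$. We have $0\notin\Psi$, since otherwise $P$ would surject onto the additive group of $F$, which is not compactly generated. Put
\[
\delta(v)=\min_{\lambda\in\Psi}\lambda(v),\qquad \CC=\{v\in V\mid\delta(v)>0\}.
\]
If $\Psi$ is empty, then $U=1$ and $\CC=V$.

\begin{lemma}\label{lem:cone}
The cone $\CC$ is non-empty if and only if $\mathbf G$ is contracting.
\end{lemma}

\begin{proof}
A vector lies in $\CC$ if and only if all weights of $\fu$ are positive on it. The group $W_0$ permutes the weights of $\fr$, and $V^{W_0}$ is spanned by the cocharacters of the center of $\mathbf H$. If $v\in\CC$, then the weights of $\fr$ are positive on the $W_0$-average of $v$, hence on a nearby rational point of $V^{W_0}$. Conversely, adding a small strictly dominant vector to a central cocharacter that contracts $\fr$ gives a point of $\CC$.
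\end{proof}

\begin{lemma}\label{lem:P}
Let $B\subset U$ be compact.
\begin{enumerate}
\item For each $\lambda\in\Psi$ there is a $\Lambda$-equivariant quotient $\theta_\lambda:U\to U_\lambda$ on which conjugation by $a\in\Lambda$ multiplies Haar measure by $e^{-c_\lambda\lambda(a)}$, with $c_\lambda\ge1$.
\item For every $M$, the union of the sets $aBa^{-1}$ with $\delta(a)\ge-M$ is relatively compact. For every neighborhood $U'$ of $1$ in $U$, there is $R$ such that $aBa^{-1}\subset U'$ whenever $\delta(a)\ge R$.
\item Suppose that $\mathbf G$ is not reductive, and let $R\ge1$. Every element of the group generated by the sets $aBa^{-1}$ with $|a|\le R$ has word length $O(R)$ in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the reductive case, divide $U$ by the unipotent radical of the standard parabolic subgroup of semisimple rank one attached to $\lambda$. Otherwise, take a one-dimensional quotient of $\fu/[\fu,\fu]$ of weight $\lambda$.

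(2) There is a $\Lambda$-equivariant homeomorphism $\fu\to U$ sending $0$ to $1$. It is given by the exponential map in characteristic zero, and by root coordinates in the reductive case \cite[\S21]{Bor}. On $\fu$, both statements follow because each weight is a non-empty sum of elements of $\Psi$.

(3) This is the exponential distortion of $U$; compare \cite{M0}. We include the argument. Choose a matrix embedding in which $\mathbf A$ is diagonal and $\mathbf U$ is unitriangular. Let $\|u\|$ be the largest absolute value of an entry of $u$. The unitriangular matrices with $|x_{ij}|\le e^{CR(j-i)}$ form a group. So the elements in question satisfy $\log\|u\|=O(R)$.

Choose weight vectors $e_j\in\fu$ lifting a basis of $\fu/[\fu,\fu]$. Their weights are non-zero. Conjugating by $\Lambda$, we see that $\exp(te_j)$ has word length $O(\log(2+|t|))$.

Let $U^{(i)}$ be the lower central series of $U$. The vector space $U^{(i)}/U^{(i+1)}$ has a basis of iterated brackets of vectors $e_{j_1},\dots,e_{j_i}$. The multiple of such a bracket by $t$ is the image of the iterated commutator of $\exp(te_{j_1}),\exp(e_{j_2}),\dots,\exp(e_{j_i})$. Hence an element $u\in U^{(i)}$ with $\log\|u\|=O(R)$ is congruent modulo $U^{(i+1)}$ to an element $u'$ of word length $O(R)$. Since $\log\|u'^{-1}u\|=O(R)$, we conclude by descending induction on $i$.
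\end{proof}

\subsection{Independent increments in a cone}\label{sec:DW}

Give $V$ a Euclidean structure, and let $\CK\ne V$ be a non-empty open convex cone. Up to a scalar, there is a unique homogeneous harmonic function $\Theta$ which is positive on $\CK$ and vanishes on $\partial\CK$. Its degree $\beta>0$ is the \emph{exponent} of $\CK$. We extend $\Theta$ by zero outside $\CK$. A half-space has exponent $1$, and a plane sector of angle $\vartheta$ has exponent $\pi/\vartheta$. By convention, $V$ has exponent $0$.

Let $\xi_k$ be a random walk in $V$ with $\xi_0=0$. Assume that its increments are independent and identically distributed, with mean zero, identity covariance and finite moments of all orders. For $x\in\CK$, put $\tau_x=\min\{k\ge1\mid x+\xi_k\notin\CK\}$.

\begin{theorem}[Denisov--Wachtel {\cite[Theorem 1, Corollary 2 and \S3]{DW2}}]\label{thm:DW}
There is a function $\sv\ge0$ on $\CK$ such that, for every $x\in\CK$, the finite measures
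\[
k^{\beta/2}\,\PP\big(\tau_x>k,\ (x+\xi_k)/\sqrt k\in dy\big)
\]
converge weakly to $\sv(x)\,\Theta(y)e^{-|y|^2/2}dy$. If $v\in\CK$ and $B\subset V$ is bounded, then $\sv>0$ on $tv+B$ for all large $t$.
\end{theorem}

We also need the following uniform bound, which is a consequence of the theorem:
\begin{equation}\label{eq:unif}
\PP(\tau_x>n)\le C(1+|x|)^\beta n^{-\beta/2}\qquad(x\in\CK,\ n\ge1).
\end{equation}
To see this, fix $x_0$ with $\sv(x_0)>0$, and fix $v$ such that the closed unit ball around $v$ lies in $\CK$. Put $k=k_0+\lceil|x|^2\rceil$, where $k_0$ is a large constant. Then $\sqrt k\,(v+\CK)\subset x+\CK$. By Theorem \ref{thm:DW},
\[
\PP(\tau_{x_0}>k,\ x_0+\xi_k\in x+\CK)\ge ck^{-\beta/2}.
\]
Since $\CK+\CK\subset\CK$, the Markov property gives
\[
ck^{-\beta/2}\,\PP(\tau_x>n)\le\PP(\tau_{x_0}>k+n)\le Cn^{-\beta/2}.
\]

\section{The walk on $U\backslash G$}\label{sec:walk}

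\subsection{Coordinates}

Let $E=P\backslash G$. This compact space is a finite union of open orbits of a profinite subgroup of $G$. So there is a continuous section $\sigma:E\to G$, and we may assume that $\sigma(P)=e$. The map $(u,a,s)\mapsto ua\sigma(s)$ is a homeomorphism $U\times\Lambda\times E\to G$. Under it, $dg$ is the product of a left Haar measure of $P$ and a measure $ds$ of full support on $E$.

Let $X_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. Write
\[
X_n=W_nS_n\sigma(J_n),\qquad \sigma(J_{n-1})g_n=u_na_n\sigma(J_n),
\]
with $W_n,u_n\in U$, $S_n,a_n\in\Lambda$ and $J_n\in E$. Then $S_n=S_{n-1}+a_n$ and
\begin{equation}\label{eq:W}
W_n=w_1\cdots w_n,\qquad w_i=S_{i-1}u_iS_{i-1}^{-1}.
\end{equation}
Given the past, with $J_{n-1}=s$, the step $(u_n,a_n,J_n)$ has a density $k(s;u,a,s')$ with respect to $du\,ds'$ and counting measure on $\Lambda$. Up to a positive factor depending only on $a$, it equals $\phi(\sigma(s)^{-1}ua\sigma(s'))$. So $k$ is continuous and has compact support.

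Thus $Z_n=(J_n,S_n)$ is a Markov chain on $E\times\Lambda$. It commutes with translations by $\Lambda$, and $S_n$ has bounded increments. By admissibility, it has the following property.

\medskip
$(*)$ \emph{For every finite $\Lambda'\subset\Lambda$ and all large $n$, the $n$-step density from $(s,0)$ to $(s',a)$ is positive for all $s,s'\in E$ and $a\in\Lambda'$.}

\subsection{Change of measure}\label{sec:tilt}

This subsection is the usual spectral method; see \cite{HH}. For $\nu\in V^*\otimes\mathbb C$, define an operator on $C(E)$ by
\[
L_\nu f(s)=\sum_a\iint k(s;u,a,s')\,e^{\nu(a)}f(s')\,du\,ds'.
\]
It is compact and depends holomorphically on $\nu$. For real $\nu$, its large powers have strictly positive kernels. By the Krein--Rutman theorem, its spectral radius $r(\nu)$ is then a simple eigenvalue with an eigenfunction $h_\nu>0$, and the rest of the spectrum has smaller modulus. In particular $r$ is analytic.

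\begin{lemma}\label{lem:r}
The function $\log r$ on $V^*$ tends to infinity at infinity, and its Hessian is everywhere positive definite.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be a basis of $\Lambda$. Apply $(*)$ to $\Lambda'=\{0,\pm e_j\}$, with $n=n_0$. We get $r(\nu)^{n_0}\ge ce^{\pm\nu(e_j)}$, which gives the first statement.

Fix a real $\nu$ and put $Q_\theta f=L_{\nu+i\theta}(h_\nu f)/(r(\nu)h_\nu)$. Then $Q_0$ is a Markov operator. The corresponding $n_0$-step law on $E\times\Lambda$ dominates a constant multiple of the product of $ds'$ and the uniform law on $\Lambda'$. Hence
\begin{equation}\label{eq:Q}
\|Q_\theta^{n_0}\|\le1-c|\theta|^2\qquad\text{if }|\theta(e_j)|\le\pi\text{ for all }j.
\end{equation}
For small $\theta$, the number $r(\nu+i\theta)/r(\nu)$ is an eigenvalue of $Q_\theta$. Expanding its logarithm to second order gives the second statement.
\end{proof}

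Let $\nu_0$ be the unique minimum point of $r$, and put $\rho=r(\nu_0)\le r(0)=1$. Define a continuous function on $G$ by $h(ua\sigma(s))=e^{\nu_0(a)}h_{\nu_0}(s)$, normalized so that $h(e)=1$.

From now on, $\PP$ and $\EE$ refer to the chain whose step density is
\[
k(s;u,a,s')\,\frac{e^{\nu_0(a)}h_{\nu_0}(s')}{\rho\,h_{\nu_0}(s)}.
\]
The formula \eqref{eq:W} and the property $(*)$ still hold, and
\begin{equation}\label{eq:tilt}
\int f\,d\mu^n=\rho^n\,\EE\big[f(X_n)/h(X_n)\big].
\end{equation}
We write $\PP_z$ when $Z$ starts at $z$. Without a subscript, the walk starts at $X_0=e$.

Let $\pi$ be the stationary law of $J$. It has a continuous positive density with respect to $ds$. Since $\nabla r(\nu_0)=0$, the stationary mean of $a_n$ is zero. The Hessian of $\log r$ at $\nu_0$ is the asymptotic covariance of $S_n/\sqrt n$. \emph{We give $V$ the Euclidean structure for which this covariance is the identity.}

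Let $dz$ be the product of $\pi$ and counting measure, and let $q_n(z,z')$ be the $n$-step density of $Z$ with respect to $dz$. The measure $dz$ is invariant. The \emph{reversed chain} is the chain with density $q_1(z',z)$. Let $\gamma_t$ be the Gaussian density of covariance $t\cdot\mathrm{Id}$, with respect to the Lebesgue measure giving $\Lambda$ covolume one.

\begin{lemma}\label{lem:llt}
The following hold for $Z$ and for the reversed chain, uniformly in $z=(s,a)$ and $z'=(s',a')$.
\begin{enumerate}
\item $\PP_z(\max_{i\le n}|S_i-S_0|\ge t)\le Ce^{-ct^2/n}$.
\item $q_n(z,z')=n^{-d/2}\big(\gamma_1((a'-a)/\sqrt n)+o(1)\big)$ as $n\to\infty$. In particular, $q_n\le Cn^{-d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The chain $J$ is uniformly ergodic and the increments have stationary mean zero. So the Poisson equation gives a bounded $\zeta:E\to V$ such that $S_n+\zeta(J_n)$ is a martingale. Its increments are bounded, and Azuma's inequality applies.

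(2) Put $f_{\theta,s'}(s)=\sum_b q_1((s,0),(s',b))e^{i\theta(b)}$, and take $\nu=\nu_0$ in the definition of $Q_\theta$. Then $q_n(z,z')$ is the integral of $e^{-i\theta(a'-a)}Q_\theta^{n-1}f_{\theta,s'}(s)$ over the dual torus of $\Lambda$. We have $\int f_{0,s'}\,d\pi=1$. Hence $Q_{\theta/\sqrt n}^{n-1}f_{\theta/\sqrt n,s'}(s)\to e^{-|\theta|^2/2}$, uniformly in $s$ and $s'$. The bound \eqref{eq:Q} allows us to use dominated convergence.
\end{proof}

\subsection{Marked steps}

The step density with respect to $du\,d\pi$ is continuous. So it is bounded below by some $c_0>0$ on a set
\[
\{s\in E_0,\ u\in u_*U_*,\ a=a_*,\ s'\in E_1\}.
\]
Here $E_0,E_1\subset E$ are non-empty and compact open, and $U_*\subset U$ is a compact open subgroup. A step in this set is \emph{marked} with probability $c_0$ divided by its density, using independent randomness. Other steps are not marked. The time $i$ is marked if the step from $i-1$ to $i$ is marked.

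Thus marked steps have constant density on a product set. This has three consequences.

\smallskip
(M1) After a marked step, $J$ has law $\pi(\,\cdot\mid E_1)$, independently of the past and of $S$. Let $T_0<T_1<\cdots$ be the marked times. By $(*)$, the time $T_0$ has an exponential tail, uniformly in the starting point. The pairs $(T_k-T_{k-1},\,S_{T_k}-S_{T_{k-1}})$, for $k\ge1$, are independent and identically distributed, have exponential moments, and are independent of $(T_0,S_{T_0})$. Put $\bar t=\EE[T_1-T_0]$. By the law of large numbers and the central limit theorem for $S_n$, the increment $S_{T_1}-S_{T_0}$ has mean zero and covariance $\bar t\cdot\mathrm{Id}$.

\smallskip
(M2) The marked part of $q_1$ is a constant multiple of the indicator function of $\{s\in E_0,\ s'\in E_1,\ a'-a=a_*\}$. Its transpose has the same form. So (M1) also holds for the reversed chain, with the same steps marked.

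\smallskip
(M3) Given the path of $Z$, the marks, and all $u_l$ with $l\ne i$, the element $u_i$ at a marked time $i$ is uniformly distributed on $u_*U_*$.

\begin{lemma}\label{lem:anti}
Let $D\subset U$ be compact and $m\ge0$. Condition on the path of $Z$ and the marks up to time $n$. If $\delta(S_i)\le-m$ at some marked time $i\le n$, then the conditional probability that $W_n\in D$ is at most $Ce^{-m}$. Here $C$ does not depend on $m$ or $n$.
\end{lemma}

\begin{proof}
Choose $\lambda\in\Psi$ with $\lambda(S_i)\le-m$, and condition also on the $u_l$ with $l\ne i$. By \eqref{eq:W}, we have $\theta_\lambda(W_n)=x\,\theta_\lambda(w_i)\,y$ with $x$ and $y$ fixed. By (M3) and Lemma \ref{lem:P}(1), the element $\theta_\lambda(w_i)$ is uniformly distributed on a compact open coset of volume at least $ce^{m}$. Since $U_\lambda$ is unimodular, the set $x^{-1}\theta_\lambda(D)y^{-1}$ has the same volume as $\theta_\lambda(D)$.
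\end{proof}

\section{The walk killed outside a cone}\label{sec:kill}

Let $\CK$, $\Theta$ and $\beta$ be as in \S\ref{sec:DW}, and put $\alpha=d/2+\beta$. For $b\in V$, define the survival event
\[
A_n^b=\{S_i+b\in\CK\ \text{ at every marked time } i\le n\}.
\]
By (M2), reversing time turns this into an event of the same form for the reversed chain, with $b+a_*$ in place of $b$. So each statement of this section has a counterpart for the reversed chain.

\subsection{Survival probabilities}

\begin{lemma}\label{lem:surv}
Let $z=(s,a)\in E\times\Lambda$ and $b\in V$.
\begin{enumerate}
\item $\PP_z(A_n^b)\le C(1+|a+b|)^\beta n^{-\beta/2}$, where $C$ does not depend on $z$, $b$ or $n$.
\item The measures $n^{\beta/2}\,\PP_z(A_n^b,\ S_n/\sqrt n\in dy)$ converge weakly to $\sv_b(z)\,\Theta(y)e^{-|y|^2/2}dy$, for some $\sv_b(z)\ge0$.
\item If $v\in\CK$ and $m$ is large, then $\sv_{mv}>0$ on $E\times\{0\}$.
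\end{enumerate}
\end{lemma}

\begin{proof}
By (M1), the results of \S\ref{sec:DW} apply to $\xi_k=(S_{T_k}-S_{T_0})/\sqrt{\bar t}$. This walk is independent of $x=(S_{T_0}+b)/\sqrt{\bar t}$. Put $\tau_x=0$ if $x\notin\CK$.

Let $k_\pm=\lfloor n/\bar t\pm n^{2/3}\rfloor$. By (M1) and Lemma \ref{lem:llt}(1), outside an event of probability $O(e^{-n^c})$, uniformly in $z$, we have
\[
n-2\bar t\,n^{2/3}\le T_{k_-}\le n\le T_{k_+},\qquad |S_n-S_{T_{k_-}}|\le n^{2/5}.
\]
When these inequalities hold, $\tau_x>k_+$ implies $A_n^b$, and $A_n^b$ implies $\tau_x>k_-$.

The moments of $S_{T_0}-a$ are bounded uniformly in $z$. So (1) follows from \eqref{eq:unif}. The same bound lets us integrate Theorem \ref{thm:DW} over $x$. Since $k_+/k_-\to1$, we get $\PP_z(k_-<\tau_x\le k_+)=o(n^{-\beta/2})$. Hence (2) holds with
\[
\sv_b(z)=\bar t^{\,\beta/2}\,\EE_z[\sv(x);\ x\in\CK].
\]
Finally, there is a bounded set containing $S_{T_0}$ with probability at least $1/2$, for every $z\in E\times\{0\}$. So (3) follows from the last assertion of Theorem \ref{thm:DW}.
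\end{proof}

We write $\sv_b^*$ for the corresponding function for the reversed chain, killed at the same steps.

\subsection{Bridges}

The next proof adapts the three-part decomposition of \cite[\S6]{DW1}. For Markov walks on a half-line, see also \cite{GLL}.

\begin{lemma}\label{lem:bridge}
Let $\Lambda'\subset\Lambda$ be finite, and let $f:E\times\Lambda\to[0,1]$ be measurable and zero outside $E\times\Lambda'$. Let $z=(s,a)$ and $b\in V$.
\begin{enumerate}
\item $\EE_z[f(Z_n);A_n^b]\le C(1+|a+b|)^\beta(1+|b|)^\beta n^{-\alpha}$, where $C$ does not depend on $f$, $z$, $b$ or $n$.
\item There is a constant $\kappa>0$ such that
\[
\lim_{n\to\infty}n^\alpha\,\EE_z[f(Z_n);A_n^b]=\kappa\,\sv_b(z)\int f(z')\,\sv_b^*(z')\,dz'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and put $t=(1-\varepsilon)/2$. Write $n=2n_1+k$ with $n_1=\lfloor tn\rfloor$. Let $\eta_1$ be the law of $Z_{n_1}$ under $\PP_z$, restricted to survival. Let $\eta_2$ be the analogous measure for the reversed chain started from $f\,dz$. Let $q_k^b\le q_k$ be the $k$-step density of the killed chain. Then
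\begin{equation}\label{eq:three}
\EE_z[f(Z_n);A_n^b]=\iint q_k^b(z_1,z_2)\,\eta_1(dz_1)\,\eta_2(dz_2).
\end{equation}
Taking $\varepsilon=1/3$, we get (1) from Lemma \ref{lem:surv}(1) and Lemma \ref{lem:llt}(2).

Put $F_t(y)=t^{-\alpha}\Theta(y)e^{-|y|^2/2t}$. Project $\eta_1$ and $\eta_2$ to $V$, rescale by $\sqrt n$, and multiply by $n^{\beta/2}$. By Lemma \ref{lem:surv}, the resulting measures converge weakly to $\sv_b(z)F_t\,dy$ and $(\int f\sv_b^*)F_t\,dy$. Write $I=\sv_b(z)\int f\sv_b^*$. Replacing $q_k^b$ by $q_k$ in \eqref{eq:three} and using Lemma \ref{lem:llt}(2), we obtain
\[
\limsup_n n^\alpha\,\EE_z[f(Z_n);A_n^b]\le I\iint F_t(y)\gamma_\varepsilon(y-y')F_t(y')\,dy\,dy'.
\]
As $\varepsilon\to0$, the double integral tends to $\kappa=\int F_{1/2}^2\,dy>0$.

For the lower bound, let $\CK_\omega$ be the set of points of $\CK$ at distance more than $\omega>0$ from $\partial\CK$. Suppose that $z_1$ and $z_2$ lie over $\sqrt n\,\CK_\omega$, and that $n$ is large. A path from $z_1$ to $z_2$ which is killed in its first half moves by at least $\omega\sqrt n/2$ during that half. Apply Lemma \ref{lem:llt}(1) to that half and Lemma \ref{lem:llt}(2) to the other. Treating the paths killed in the second half by reversal, we get
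\[
q_k(z_1,z_2)-q_k^b(z_1,z_2)\le C(\varepsilon n)^{-d/2}e^{-c\omega^2/\varepsilon}.
\]
Hence the lower limit in (2) is at least
\[
I\iint_{\CK_\omega\times\CK_\omega}F_t(y)\big(\gamma_\varepsilon(y-y')-C\varepsilon^{-d/2}e^{-c\omega^2/\varepsilon}\big)F_t(y')\,dy\,dy'.
\]
Let $\varepsilon\to0$ and then $\omega\to0$. The bound tends to $\kappa I$.
\end{proof}

\subsection{The distance to the walls}

Suppose now that $\Psi$ and $\CC$ are non-empty, and take $\CK=\CC$. Put
\[
\CB_n(j,R)=\{\delta(S_i)<R\ \text{ for some } j\le i\le n-j\}.
\]

\begin{lemma}\label{lem:walls}
Fix $b\in V$, $R\ge0$ and a finite set $\Lambda'\subset\Lambda$. There is $C$ such that, for all $z\in E\times\Lambda'$ and $j,n\ge1$,
\[
\PP_z\big(A_n^b,\ S_n\in\Lambda',\ \CB_n(j,R)\big)\le Cj^{-1/4}n^{-\alpha}.
\]
\end{lemma}

\begin{proof}
For $i\ge1$, put $i'=\lfloor3i/2\rfloor$. The main point is the following estimate.

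\smallskip
(a) \emph{For $\lambda\in\Psi$, we have $\EE_z\big[(1+|S_{i'}|)^\beta;\ A_{i'}^b,\ \lambda(S_i)<R\big]\le Ci^{-5/4}$.}
\smallskip

We may assume that $i$ is large. Fix a small $\varepsilon>0$ and put $\ell=i^\varepsilon$. Outside an event of probability $O(e^{-i^c})$, we have $|S_l|\le i^{1/2+\varepsilon}$ for all $l\le i'$, and every subinterval of $[1,i']$ of length $\ell$ contains a marked time. Since $|S_{i'}|\le Ci$ always, the exceptional event may be ignored.

Outside it, $A_{i'}^b$ implies that $\lambda(S_l)\ge-C\ell$ for all $l\le i'$. Put $i_1=\lfloor i/3\rfloor$ and $i_2=\lfloor2i/3\rfloor$. If also $\lambda(S_i)<R$, then the following four events occur:
\begin{enumerate}
\item[(i)] $A_{i_1}^b$;
\item[(ii)] $|S_{i_2}|\le i^{1/2+\varepsilon}$ and $|\lambda(S_{i_2})+\lambda(S_i-S_{i_2})|\le C\ell$;
\item[(iii)] $\lambda(S_l-S_i)\ge-C\ell$ for $i_2\le l\le i$;
\item[(iv)] $\lambda(S_l-S_i)\ge-C\ell$ for $i\le l\le i'$.
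\end{enumerate}

The event (i) has probability at most $Ci^{-\beta/2}$. Given the path up to time $i_1$, the law of $Z_{i_2}$ is at most $Ci^{-d/2}dz$. At the cost of a factor $Ci^{-d/2}$, we may therefore give $J_{i_2}$ the law $\pi$ and sum over the values of $S_{i_2}$. The law of the later increments does not depend on $S_{i_2}$. Once they are given, at most $C\ell\,i^{(d-1)(1/2+\varepsilon)}$ values of $S_{i_2}$ satisfy (ii).

Apply Lemma \ref{lem:surv}(1) to the half-space $\{\lambda>0\}$. It shows that, given the path up to time $i$, the event (iv) has probability at most $C\ell i^{-1/2}$. Since $J$ is now stationary from time $i_2$ on, the same lemma for the reversed chain gives the same bound for (iii).

Altogether, the expectation in (a) is at most
\[
C\,i^{\beta(1/2+\varepsilon)}\cdot i^{-\beta/2}\cdot i^{-d/2}\,\ell\,i^{(d-1)(1/2+\varepsilon)}\cdot\ell^2i^{-1}=C\,i^{-3/2+(\beta+d+2)\varepsilon}.
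\]
For small $\varepsilon$, this gives (a).

If $i\le3n/5$, then $n-i'\ge n/10$. Apply the Markov property at time $i'$, Lemma \ref{lem:bridge}(1) and (a). We get
\[
\PP_z\big(A_n^b,\ S_n\in\Lambda',\ \delta(S_i)<R\big)\le Ci^{-5/4}n^{-\alpha}.
\]
Summing over $j\le i\le3n/5$ gives the required bound for these indices.

The law of $Z_1$ is at most $C\,dz$, and is carried by $E\times\Lambda''$ for a fixed finite set $\Lambda''$. We may thus reverse time on $[1,n]$. The indices $3n/5<i\le n-j$ are then covered by the same estimate for the reversed chain.
\end{proof}

\section{Contracting groups}\label{sec:contr}

In this section $\CC$ is non-empty, $\beta$ is its exponent, and $\alpha=d/2+\beta$.

\subsection{Existence of the limit}

\begin{proposition}\label{prop:lim}
For every $f\in C_c(G)$, the sequence $n^\alpha\,\EE[f(X_n)]$ converges. The limit is positive for some $f\ge0$.
\end{proposition}

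\begin{proof}
If $\Psi$ is empty, then $U=1$ and the statement is Lemma \ref{lem:llt}(2). Assume that $\Psi$ is non-empty.

By uniform approximation on a compact open set, it suffices to consider the probability of
\[
\Omega_n=\{W_n\in D,\ S_n=a',\ J_n\in E'\},
\]
where $D\subset U$ and $E'\subset E$ are compact open and $a'\in\Lambda$. Choose $v\in\CC$ with $\delta(v)\ge1$. The events $A_n^{mv}$ increase with $m\in\mathbb N$, and their union is the whole space. We prove two statements.

\smallskip
(a) \emph{We have $\sup_n n^\alpha\,\PP(\Omega_n\setminus A_n^{mv})\to0$ as $m\to\infty$.}
\smallskip

If $A_n^{lv}$ fails, then $\delta(S_i)\le-l$ at some marked time $i\le n$. By Lemma \ref{lem:anti} and Lemma \ref{lem:bridge}(1),
\[
\PP(\Omega_n\setminus A_n^{mv})\le\sum_{l\ge m}Ce^{-l}\,\PP\big(A_n^{(l+1)v},\ S_n=a'\big)\le Cn^{-\alpha}\sum_{l\ge m}e^{-l}(1+l)^{2\beta}.
\]
This gives (a).

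\smallskip
(b) \emph{For fixed $b=mv$, the sequence $n^\alpha\,\PP(\Omega_n\cap A_n^b)$ converges.}
\smallskip

Let $\varepsilon>0$. By Lemma \ref{lem:walls}, we may choose $j_0$ such that
\begin{equation}\label{eq:j0}
\PP\big(A_n^b,\ S_n=a',\ \CB_n(j_0,0)\big)\le\varepsilon n^{-\alpha}\qquad\text{for all }n.
\end{equation}
Suppose that $S_n=a'$ and that $\CB_n(j_0,0)$ fails. Since the increments of $S$ are bounded, $\delta(S_i)$ is then bounded below for $0\le i\le n$ by a constant depending only on $j_0$ and $a'$. The $u_i$ lie in a fixed compact set $B$. So, by Lemma \ref{lem:P}(2), all the factors $w_i$ in \eqref{eq:W} lie in a compact open subgroup $U'$ which does not depend on $n$. We may assume that $D\subset U'$.

Choose an open normal subgroup $U''$ of $U'$ with $DU''=D$. Next, choose $R\ge0$ such that $aBa^{-1}\subset U''$ whenever $\delta(a)\ge R$. Finally, choose $j$ such that \eqref{eq:j0} also holds with $\CB_n(j,R)$ in place of $\CB_n(j_0,0)$.

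If $S_n=a'$ and both of these events fail, then $w_i\in U''$ for $j<i\le n-j$. Hence $\Omega_n$ occurs if and only if the event
\[
\Omega_n'=\{w_1\cdots w_j\,w_{n-j+1}\cdots w_n\in D,\ S_n=a',\ J_n\in E'\}
\]
occurs. Therefore
\begin{equation}\label{eq:approx}
\big|\PP(\Omega_n\cap A_n^b)-\PP(\Omega_n'\cap A_n^b)\big|\le2\varepsilon n^{-\alpha}.
\end{equation}

Condition on the first $j$ steps and their marks, which we denote by $\omega$. Let $f_\omega(z)$ be the probability that $j$ further steps, started at $z$, survive and satisfy the conditions imposed by $\Omega_n'$ on the last $j$ steps. This function does not depend on $n$. It vanishes outside $E\times\Lambda'$, for a finite set $\Lambda'$ which does not depend on $\omega$. By the Markov property,
\[
\PP(\Omega_n'\cap A_n^b)=\EE\Big[\mathbf 1_{A_j^b}\ \EE_{Z_j}\big[f_\omega(Z_{n-2j});A_{n-2j}^b\big]\Big].
\]
By Lemma \ref{lem:bridge} and dominated convergence, $n^\alpha$ times this expression converges. By \eqref{eq:approx}, the upper and lower limits in (b) differ by at most $4\varepsilon$. As $\varepsilon$ is arbitrary, (b) follows.

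The statements (a) and (b) show that $n^\alpha\,\PP(\Omega_n)$ converges.

It remains to find a positive limit. Take $a'=0$ and $E'=E$. By Lemma \ref{lem:surv}(3) and Lemma \ref{lem:bridge}(2), for large $m$ the sequence $n^\alpha\,\PP(A_n^{mv},S_n=0)$ has a limit $c_1>0$. Choose $j_0$ as in \eqref{eq:j0} with $\varepsilon=c_1/2$, and let $U'$ be the resulting subgroup. Then $\liminf n^\alpha\,\PP(W_n\in U',S_n=0)\ge c_1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}(1)}\label{sec:pf1}

The argument also applies to reductive groups in any characteristic. By Lemma \ref{lem:cone}, Proposition \ref{prop:lim} and \eqref{eq:tilt}, the measures $\rho^{-n}n^\alpha\mu^n$ converge vaguely to a non-zero Radon measure $\eta$. For $k\ge1$ we have
\[
\phi_{n+k}(g)=\int\phi_k(x^{-1}g)\,\mu^n(dx).
\]
As $g$ ranges over a compact set, the functions $x\mapsto\phi_k(x^{-1}g)$ are supported in a common compact set and form a compact family for the uniform norm. Hence $\rho^{-n}n^\alpha\phi_n(g)$ converges, uniformly on compact sets, to
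\[
\psi(g)=\rho^{-k}\int\phi_k(x^{-1}g)\,\eta(dx).
\]
This holds for every $k$. Fix $x$ in the support of $\eta$. For given $g$, we may choose $k$ with $\phi_k(x^{-1}g)>0$. So $\psi(g)>0$. \qed

\subsection{Proof of Theorem \ref{thm:red}}\label{sec:pfred}

By \S\ref{sec:pf1}, it remains to show that $\beta=|\Phi^+_{\rm nd}|$.

Identify $C(E)$ with the space of continuous functions on $G$ such that $f(uag)=e^{\nu(a)}f(g)$ for $u\in U$ and $a\in\Lambda$. Then $L_\nu f(x)=\int f(xg)\,\mu(dg)$. The character $e^\nu$ of $\Lambda$ extends uniquely to a positive character $\chi_\nu$ of $\mathbf M(F)$. The functions which transform by $\chi_\nu$ under $\mathbf{MN}(F)$ form a closed $L_\nu$-stable subspace $I_\nu$. By the Iwasawa decomposition, $I_\nu$ contains a strictly positive function. So the spectral radius of $\mu$ on $I_\nu$ is $r(\nu)$.

Let $\nu_1$ be such that $\chi_{\nu_1}$ is the square root of the modulus character of $\mathbf{MN}(F)$. The smooth vectors of $I_{\nu_1+\nu}$ form a normalized principal series representation. Its composition factors do not change if $\nu$ is replaced by $w\nu$ with $w\in W_0$ \cite[Theorem 2.9]{BZ}. Hence a locally constant, compactly supported density has the same spectral radius on $I_{\nu_1+\nu}$ and on $I_{\nu_1+w\nu}$.

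Now $\phi$ is a uniform limit of such densities, supported in a common compact set. The spectral radius is norm continuous on compact operators. Therefore
\[
r(\nu_1+w\nu)=r(\nu_1+\nu)\qquad(w\in W_0,\ \nu\in V^*).
\]
Since the minimum point of $r$ is unique, $\nu_0-\nu_1$ is fixed by $W_0$. So the Hessian at $\nu_0$, and with it the Euclidean structure of $V$, is $W_0$-invariant.

The cone $\CC$ is a Weyl chamber. The product of the roots in $\Phi^+_{\rm nd}$ is the anti-invariant polynomial of least degree. Its Laplacian is anti-invariant of smaller degree, and so vanishes. The product is positive on $\CC$ and zero on $\partial\CC$. Thus it equals $\Theta$ up to a scalar, and $\beta=|\Phi^+_{\rm nd}|$. \qed

\subsection{An example with a varying exponent}\label{sec:ex}

Let $G=GL_2(F)\ltimes F^2$, with $F$ of characteristic zero. In the usual coordinates on $V$, we have $\CC=\{v_1>v_2>0\}$. The function $r$ depends only on the image of $\mu$ in $GL_2(F)$. By \S\ref{sec:pfred}, the coordinates $v_1-v_2$ and $v_1+v_2$ are uncorrelated. Let $\sigma_1^2$ and $\sigma_2^2$ be their variances. The angle of $\CC$ is $\arctan(\sigma_2/\sigma_1)$, so
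\[
\alpha=1+\frac{\pi}{\arctan(\sigma_2/\sigma_1)}.
\]

Convolve $\mu$ with a finitely supported probability measure $\zeta$ on the scalar matrices $\varpi^j$, with $\zeta(\{1\})>0$. The result is admissible, and $r$ is multiplied by the Laplace transform of $\zeta$. Choose $\zeta$ so that $e^{\nu_0}\zeta$ is symmetric. Then $\nu_0$ and $\sigma_1$ do not change, while $\sigma_2^2$ can be increased by any positive amount. So the exponent takes every value between $3$ and its value for $\mu$. In particular, it can be irrational.

\section{Non-contracting groups}\label{sec:B}

In this section we prove Theorem \ref{thm:gen}(2). By Lemma \ref{lem:cone}, the cone $\CC$ is empty. In particular, $\mathbf G$ is not reductive.

\subsection{The upper bound}

Since $\CC$ is empty, there is a relation $\sum_{\lambda\in\Psi}t_\lambda\lambda=0$ with all $t_\lambda\ge0$ and some $t_{\lambda_0}>0$. Hence $\delta(a)>-m$ implies $|\lambda_0(a)|\le Cm$. Recall that $\lambda_0\ne0$.

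Let $\Omega\subset G$ be compact. By Lemma \ref{lem:anti},
\[
\PP(X_n\in\Omega)\le Ce^{-m}+\PP\big(|\lambda_0(S_{T_k})|\le Cm\ \text{ whenever } T_k\le n\big).
\]
Outside an event of probability $O(e^{-cn})$, there are at least $n/(2\bar t)$ marked times up to $n$. By (M1), the sequence $\lambda_0(S_{T_k})$ is a centered random walk with positive variance. By the central limit theorem, for large $m$ it moves by more than $2Cm$ in $m^2$ steps with probability bounded away from zero. Therefore
\[
\PP(X_n\in\Omega)\le Ce^{-m}+Ce^{-cn/m^2}.
\]
Take $m=\lceil n^{1/3}\rceil$. By \eqref{eq:tilt}, we get $\mu^n(\Omega)\le C\rho^ne^{-cn^{1/3}}$. The upper bound follows, since $\phi_{n+1}(g)=\int\phi(x^{-1}g)\,\mu^n(dx)$.

\subsection{The lower bound}

We confine the walk to a ball, as Alexopoulos \cite{Ale} did for polycyclic groups. The distortion estimate of Lemma \ref{lem:P}(3) takes the place of symmetry.

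Let $R$ be large and put $k=\lfloor\varepsilon R^2\rfloor$, where $\varepsilon>0$ is a small constant. Start $Z$ at any point with $|S_0|\le R/2$. By Lemma \ref{lem:llt}(2), we have $|S_k|\le R/2$ with probability at least $1/4$. By Lemma \ref{lem:llt}(1), the walk leaves the ball of radius $R$ by time $k$ with probability at most $1/8$. Iterating, we get
\begin{equation}\label{eq:ball}
\PP\Big(\max_{i\le n}|S_i|\le R\Big)\ge e^{-C(1+n/R^2)}.
\end{equation}

Let $B$ be a symmetric compact open generating set of $G$. We take it to contain $e$ and the compact set in which $g$ varies. On the event in \eqref{eq:ball}, we have $h(X_n)\le e^{CR}$. By \eqref{eq:W} and Lemma \ref{lem:P}(3), we also have $X_n\in B^l$, where $l=\lceil C_1R\rceil$ and $C_1$ is a constant. So \eqref{eq:tilt} gives
\begin{equation}\label{eq:Bl}
\mu^n(B^l)\ge\rho^ne^{-C(R+n/R^2)}.
\end{equation}

Choose $n_0$ such that $\phi_{n_0}\ge c$ on $B^3$. Let $x=b_1\cdots b_{l+1}$ with $b_i\in B$. In the integral defining $\phi_{(l+1)n_0}(x)$, restrict the $i$-th intermediate point to $b_1\cdots b_iB$. Each of these sets has the same volume as $B$, and each increment then lies in $B^3$. This shows that $\phi_{(l+1)n_0}\ge e^{-Cl}$ on $B^{l+1}$.

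Given a large integer $N$, put $R=N^{1/3}$ and $n=N-(l+1)n_0$. For $g\in B$, the last estimate and \eqref{eq:Bl} give
\[
\phi_N(g)\ge\int_{B^l}\phi_{(l+1)n_0}(x^{-1}g)\,\mu^n(dx)\ge\rho^ne^{-CN^{1/3}}\ge\rho^Ne^{-CN^{1/3}},
\]
since $\rho\le1$. This completes the proof of Theorem \ref{thm:gen}. \qed

\end{document}
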